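\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition*}{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\mc}[1]{\mathcal{#1}}

\title[Strong uniqueness in dimension three]{Strong uniqueness and time-analyticity of the Ricci flow in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Shi's solution is the only complete Ricci flow emanating from a complete three-dimensional metric of bounded curvature. The initial metric may be arbitrarily collapsed, and nothing is assumed about the curvature of the competing flow. In dimension three, the standard theorems on uniqueness and time-analyticity therefore need a curvature bound only at the initial time. The proof combines a pseudolocality estimate on local covers of space-time with a linking argument in the collapsed part of the initial manifold.
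\end{abstract}
\maketitle

\section{Introduction.}

Let $(M,g_0)$ be a complete Riemannian manifold. By a \emph{complete solution} of the Ricci flow
\begin{equation}\label{eq:rf}
\partial_t g=-2\Rc(g),\qquad g(0)=g_0,
\end{equation}
we mean a smooth solution on $M\times[0,T]$ for which every $g(t)$ is complete.

When $g_0$ has bounded curvature, Shi \cite{Shi} constructed a complete solution of bounded curvature, extending Hamilton's theorem for compact $M$ \cite{Hamilton}. We denote by $g_S(t)$, $t\in[0,T_*)$, the maximal such solution with curvature bounded on compact time intervals. Within the class of bounded curvature, solutions are unique forward in time \cite{ChenZhu} and backward in time \cite{KotschwarBU}, and Kotschwar \cite{KotschwarTA} showed that they are real-analytic in $t$.

Each of these results assumes a curvature bound on all of space-time, which is a hypothesis on the unknown solution. One would like to assume it only of the initial data. We show that this is possible in dimension three.

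\begin{theorem}\label{thm:unique}
Let $(M^3,g_0)$ be complete with bounded curvature, and let $g(t)$ be any complete solution of \eqref{eq:rf} on $M\times[0,T]$. Then $g(t)=g_S(t)$ for all $t\in[0,T]\cap[0,T_*)$.
\end{theorem}

The time $T_*$ is a natural limit for such a statement, since a complete solution can survive a period of unbounded curvature \cite{GiesenTopping}. Up to that time, we obtain the following form of the results of \cite{KotschwarTA}.

\begin{corollary}\label{cor:analytic}
In the setting of Theorem \ref{thm:unique}, let $\Omega\le T$ with $\Omega<T_*$. Then $t\mapsto g(t)$ is a real-analytic map from $(0,\Omega)$ to the Banach space of bounded continuous $2$-tensors on $(M,g_0)$. Two solutions of this kind on $M\times[0,\Omega]$ which agree at one time in $(0,\Omega)$ agree at all times.
\end{corollary}

Uniqueness among all complete solutions is known as \emph{strong uniqueness}. It was introduced by B.-L.~Chen \cite{Chen}, who proved it in dimension three for initial metrics of bounded curvature which are either nonnegatively curved or of positive injectivity radius. On surfaces it holds without restriction, by work of Topping \cite{ToppingU}. Lee \cite{Lee} proved uniqueness in every dimension among solutions with $|\Rm|\le C/t$. Recently, Huang and Peng \cite{HP1,HP2} extended Perelman's pseudolocality theorem to arbitrary complete solutions. They deduced strong uniqueness theorems in all dimensions, and in particular answered Chen's question for Euclidean space.

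Pseudolocality requires balls that are almost Euclidean at a definite scale. It therefore reaches initial metrics which are noncollapsed, or become so on a cover. A metric of bounded curvature can, however, collapse arbitrarily fast at infinity, even on $\RR^3$, and then no cover is available.

The difficulty in the collapsed case is real. If a long thin flat cylinder is capped off far away, the cap can travel down the cylinder at arbitrarily high speed, so no \emph{local} curvature estimate holds there. A cap can even arrive from infinity: Topping's contracting cusps are Ricci flows on a torus which start from the complete hyperbolic metric on the punctured torus (see \cite{ToppingS}). Their products with a circle are complete at every time, and escape Theorem \ref{thm:unique} only because the underlying manifold changes at $t=0$. Any proof must therefore use the topology of space-time.

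Theorem \ref{thm:unique} follows from an a priori estimate, which needs somewhat less than bounded initial curvature.

\begin{theorem}\label{thm:main}
There are universal constants $\delta_0,T_0>0$ with the following property. Let $M^3$ be noncompact, and suppose that $R(g_0)\ge-1$ and
\[
(1+\delta_0)^{-1}\hat g\le g_0\le(1+\delta_0)\hat g
\]
for some complete metric $\hat g$ with $|\Rm(\hat g)|\le1$. Then every complete solution of \eqref{eq:rf} on $M\times[0,T]$ satisfies
\begin{equation}\label{eq:main}
|\Rm|\le 1/t\qquad\text{on }M\times(0,\min\{T,T_0\}].
\end{equation}
\end{theorem}

Together with Lee's theorem, this gives strong uniqueness for a class of initial metrics that may be both collapsed and of unbounded curvature.

\begin{corollary}\label{cor:unbounded}
If $g_0$ is as in Theorem \ref{thm:main}, then any two complete solutions of \eqref{eq:rf} on $M\times[0,T]$ agree for $t\le\min\{T,T_0\}$.
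\end{corollary}

\subsection{Remarks on the proof}

Suppose that \eqref{eq:main} fails near a point $x$ at a small time. If the short loops at $x$ were essential in a space-time neighborhood of $x$, we could unwrap them and apply pseudolocality in the cover. So one of these loops bounds a disc in that neighborhood. Since space-time is a product, we can project the disc to the initial slice.

The projected disc may be very long, but it satisfies two constraints. Away from $x$, it avoids every point at which \eqref{eq:main} holds. It also has degree zero under every map to $S^2$ that has controlled Lipschitz constant and is suitably normalized at $x$, because the heat equation extends such a map to space-time. The second half of the proof shows that a collapsed open $3$-manifold cannot carry a disc of this kind at each bad point. The main step uses the symmetry of linking numbers to produce a collapsed orientable surface with an odd number of boundary components, which is impossible.

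The covers we use are incomplete and are not products in time, so the results of \cite{HP1,HP2} do not apply to them. We prove the version of pseudolocality we need in Section \ref{sec:entropy}. It follows the plan of Perelman \cite{Perelman} and uses minimizers of the local entropy, as do Wang \cite{Wang} and Huang--Peng \cite{HP2}. We replace the pointwise Harnack inequality by an integral inequality for the conjugate heat equation with a singular potential.

\subsection{Higher dimensions}

Sections \ref{sec:barriers} and \ref{sec:entropy} hold in every dimension. The linking argument does not, and we do not know whether Theorem \ref{thm:unique} is true for $n\ge4$. A test case is $S^3\times\RR$ with a $T^2$-invariant metric collapsing rapidly toward a strip. We also make no claim about arbitrary complete initial metrics in dimension three.

\section{Notation and conventions}

\subsection{The flow}

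We write $d_t$ and $B_t$ for distances and balls with respect to $g(t)$, and set $\Box=\partial_t-\Delta$. Unless stated otherwise, $C$ denotes a constant depending only on the dimension. For a complete solution on $M\times[0,T]$ and $0<\tau\le T$, the \emph{regular set} is
\[
\mc R_\tau=\big\{x\in M:\ |\Rm|\le 1/t\ \text{ on }B_t(x,\sqrt t)\text{ for all }t\in(0,\tau]\big\}.
\]
It is closed, and each point belongs to $\mc R_\tau$ for all sufficiently small $\tau$.

\subsection{Reference metrics}

By \cite[Theorem 1.3]{CFG}, for each $\epsilon>0$ there are constants $\Lambda_k$ and $\rho>0$ such that every complete $3$-dimensional metric with $|\Rm|\le1$ is within a factor $e^\epsilon$ of a metric $\bar g$ satisfying
\begin{enumerate}
\item[(R1)] $|\nabla^k\Rm|\le\Lambda_k$ for all $k\ge0$;
\item[(R2)] no geodesic loop at $x$ of length less than $\rho$ is contractible in $B(x,\rho)$.
\end{enumerate}
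Property (R2) holds because $B(x,\rho)$ lies in an open set which has a cover of injectivity radius greater than $\rho$. We call $\bar g$ a \emph{reference metric}, and take $\rho$ small compared with $\Lambda_0^{-1/2}$. Balls, distances and geodesics without a subscript refer to $\bar g$.

\subsection{Collapsing theory}

We use two further results.

\smallskip
(C1) (Cheeger--Gromov \cite[Theorem 0.1]{CG2}.) There are $c_1,c_2>0$ such that every complete $3$-manifold has an open subset carrying an $F$-structure of positive rank, with the following properties. The subset contains each point $p$ for which $|\Rm|\le c_2^2\inj(p)^{-2}$ on the ball of radius $\inj(p)/c_2$ about $p$. The orbit through $p$ has diameter at most $c_1\inj(p)$.

The orbits are compact connected submanifolds of positive dimension, given by torus actions on local finite covers. A union of orbits is called \emph{saturated}. Each orbit has arbitrarily small saturated neighborhoods, and a cover by saturated open sets admits a smooth invariant partition of unity \cite{CG1}.

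\smallskip
(C2) (Fukaya \cite{Fukaya1,Fukaya2}.) Suppose pointed complete orientable $3$-manifolds $M_i$ satisfying (R1) converge to a $2$-dimensional space $X$. Then $X$ is a Riemannian orbifold, and $M_i$ is locally a free finite quotient of a circle bundle over a disc. Since $M_i$ is orientable, $X$ has no reflector lines, so its singular points are isolated. Over a neighborhood of each smooth point there are circle bundle projections from open subsets of $M_i$. These are Gromov--Hausdorff approximations and almost Riemannian submersions.

\subsection{Linking numbers}

Let $M^3$ be simply connected and oriented. The linking number $\lk(\gamma,Z)$ of two disjoint $1$-cycles is the intersection number of $Z$ with any $2$-chain bounded by $\gamma$. It is symmetric in $\gamma$ and $Z$.

Fix a point $N\in S^2\subset\RR^3$. A closed curve $Z$ is \emph{$r$-visible from $x$} if $Z=G^{-1}(N)$ for a smooth map $G:M\to S^2$ which has $N$ as a regular value and satisfies
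\[
|dG|\le\frac1{10r},\qquad G(x)=-N.
\]

\section{Barriers and caloric extensions}\label{sec:barriers}

In this section, $g(t)$ is a complete solution.

\begin{lemma}\label{lem:barrier}
There is $C_0=C_0(n)$ such that, for $x\in\mc R_\tau$, the function
\[
\sigma_x(y,t)=\sqrt{d_t(x,y)^2+t}+C_0\sqrt t
\]
is continuous and proper on $M\times[0,\tau]$. For $t>0$ it satisfies $|\nabla\sigma_x|\le1$, and $\Box\sigma_x\ge0$ in the barrier sense.
\end{lemma}

\begin{proof}
If $t_j\to t$, then $g(t_j)\to g(t)$ on the compact set $\overline{B_t(x,2A)}$, so this set eventually contains $B_{t_j}(x,A)$. This gives continuity and properness.

Write $d=d_t(x,\cdot)$. Where $d\ge\sqrt t$, Perelman's estimate \cite[Lemma 8.3(a)]{Perelman} gives $\Box d\ge-C/\sqrt t$. Where $d\le\sqrt t$, the curvature bound and Laplacian comparison give $d\,\Box d\ge-C$. In both cases $\Box\sqrt{d^2+t}\ge-C/\sqrt t$.
\end{proof}

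\begin{lemma}\label{lem:caloric}
Suppose $\mc R_\tau\ne\emptyset$, and let $\varphi:M\to\RR^m$ be smooth and bounded with $|\nabla\varphi|_{g(0)}\le L$. Then there is a bounded solution of $\Box\hat\varphi=0$ on $M\times[0,\tau]$ with initial value $\varphi$, and
\begin{equation}\label{eq:osc}
|\hat\varphi(y,t)-\varphi(z)|\le L\,\sigma_z(y,t)\qquad\text{for all }z\in\mc R_\tau .
\end{equation}
If $|\varphi|\equiv1$, then $|\hat\varphi|^2\ge1-2L^2t$.
\end{lemma}

\begin{proof}
We obtain $\hat\varphi$ as a limit of solutions of Dirichlet problems. Since $\sigma_z$ is a proper supersolution, the maximum principle holds for subsolutions that are bounded above, and it permits comparison with multiples of $\sigma_z$. Applied to the components of $\hat\varphi-\varphi(z)$, it gives \eqref{eq:osc}.

Let $\eta=(1-\sigma_z/A)_+$. On a Ricci flow we have $\Box|\nabla\hat\varphi|^2=-2|\nabla^2\hat\varphi|^2$ and $\Box|\hat\varphi|^2=-2|\nabla\hat\varphi|^2$. Hence
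\[
\eta^2|\nabla\hat\varphi|^2+4A^{-2}|\hat\varphi|^2
\]
is a subsolution, in the barrier sense, where $\eta>0$. Applying the maximum principle and letting $A\to\infty$, we get $|\nabla\hat\varphi|\le L$. The last claim follows from $\Box(1-|\hat\varphi|^2)\le2L^2$.
\end{proof}

\section{The main argument}

Let $M^3$ be simply connected, with a reference metric $\bar g$. The following definition records what survives at time zero of a failure of \eqref{eq:main}.

\begin{definition*}
A closed set $\mc R\subset M$ has the \emph{disc property at scale $r$} if, for every $x\notin\mc R$, there is a geodesic loop $\gamma_x$ at $x$ of length at most $3r$ such that
\begin{enumerate}
\item[(a)] $\gamma_x$ bounds a singular disc whose image $S_x$ satisfies $S_x\cap\mc R\subset B(x,10r)$;
\item[(b)] $\lk(\gamma_x,Z)=0$ for every curve $Z$ that is $r$-visible from $x$.
\end{enumerate}
\end{definition*}

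Theorem \ref{thm:main} is a consequence of two propositions, one analytic and one purely geometric.

\begin{proposition}\label{prop:discs}
There are universal constants $\delta_1,\theta>0$, and a constant $r_0=r_0(\Lambda_0)>0$, with the following property. Let $g(t)$ be a complete solution on $M\times[0,T]$ with $R(g(0))\ge-1$, and with $g(0)$ within a factor $1+\delta_1$ of $\bar g$. If $r\le r_0$ and $\tau\le\min\{T,\theta r^2\}$, then $\mc R_\tau$ has the disc property at scale $r$.
\end{proposition}

\begin{proposition}\label{prop:geom}
There is $r_1>0$, depending only on $\rho$ and the $\Lambda_k$, with the following property. If $M$ is noncompact and a closed set $\mc R\subset M$ has the disc property at some scale $r\le r_1$, then $\mc R=M$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}

We assume the two propositions for now. The hypotheses and conclusion of the theorem pass between $M$ and its universal cover, so we may take $M$ to be simply connected.

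Let $\delta_0=\delta_1/10$, and choose a reference metric $\bar g$ within a factor $1+\delta_0$ of $\hat g$. Its constants $\rho$ and $\Lambda_k$ are universal. Put $r=\min\{r_0,r_1\}$, $T_0=\theta r^2$, and $\tau=\min\{T,T_0\}$. The two propositions give $\mc R_\tau=M$, which implies \eqref{eq:main}. \qed

\medskip
We prove Proposition \ref{prop:discs} in the next two sections, and Proposition \ref{prop:geom} in Section \ref{sec:geom}.

\section{Pseudolocality on a local cover}\label{sec:entropy}

Throughout this section, $g(t)$ is a complete solution on $M^n\times[0,t_1]$, $x\in\mc R_{t_1}$, and $r>0$. Let
\begin{equation}\label{eq:U}
U=\{(y,t)\in M\times[0,t_1]:\ d_t(x,y)<2r\}.
\end{equation}
Let $\tilde U$ be the universal cover of $U$, and let $\tilde x$ be a lift of the worldline of $x$.

The time slices of $\tilde U$ carry the lifted metrics. Closed balls about $\tilde x$ of any fixed radius less than $2r$ are images of closed tangent balls under the exponential map, so together they form a compact subset of $\tilde U$. The proof of Lemma \ref{lem:barrier} is local along minimizing geodesics, so its differential inequalities also hold for $\sigma_{\tilde x}$ on these balls.

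We assume, for small $\delta$ and $\theta$, that
\begin{enumerate}
\item[(H)] $t_1\le\theta r^2$, and $\overline{B_0(\tilde x,r)}$ lies in a coordinate chart on which $R\ge-r^{-2}$ and $g(0)$ is within a factor $1+\delta$ of the Euclidean metric.
\end{enumerate}

\subsection{The local entropy}

For $u=(4\pi\tau)^{-n/2}e^{-f}$, define
\[
w=\tau(2\Delta f-|\nabla f|^2+R)+f-n
\]
and
\[
v[u]=wu=\tau\Big(-2\Delta u+\frac{|\nabla u|^2}{u}+Ru\Big)-u\log u-\Big(n+\frac n2\log4\pi\tau\Big)u .
\]
For a domain $\Omega$, let $\mu(\Omega,g,\tau)$ be the infimum of $\int v[\omega^2]\,dg$ over $\omega\in C_c^\infty(\Omega)$ with $\int\omega^2=1$.

\begin{lemma}\label{lem:entropy}
Under \emph{(H)}, for all $b\in(0,t_1]$ and $0<\tau_0\le\theta r^2$,
\[
\mu\big(B_b(\tilde x,r/2),g(b),\tau_0\big)\ge-C(\delta+\theta).
\]
\end{lemma}

\begin{proof}
Rescale so that $r=1$. Choose a smooth connected domain $\Omega$ between $B_b(\tilde x,1/2)$ and $B_b(\tilde x,3/5)$, and write $\mu=\mu(\Omega,g(b),\tau_0)$. We may assume $\mu<0$.

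\smallskip
\noindent\emph{The final data.}
By \cite{Rothaus}, there is a minimizer $\omega$ which is positive and smooth in $\Omega$, vanishes on $\partial\Omega$, and satisfies $v[\omega^2]=\mu\omega^2$. Let $\beta$ be a smooth convex approximation of $y\mapsto y_+$, with $0\le\beta'\le1$, that vanishes exactly on $(-\infty,y_0]$. Here $y_0>0$ is a small regular value of $\omega$. Put $u_b=\beta(\omega)^2$.

Since $\Delta\beta(\omega)\ge\beta'(\omega)\Delta\omega$ and $\Delta\omega$ is bounded, we can choose $\beta$ so that
\begin{equation}\label{eq:final}
\int\big(v[u_b]-\mu u_b\big)_+\le\theta,\qquad \frac34\le\int u_b\le1 .
\end{equation}
The function $u_b$ is smooth and compactly supported in $\Omega$.

\smallskip
\noindent\emph{The potential.}
Fix a small $a\in(0,b)$. Let $s=1-\sigma_{\tilde x}$, and let $\mc D$ be the set where $s>0$ and $a\le t\le b$. Its time slices are balls about $\tilde x$. For small $\theta$ we have $s\ge1/4$ on the support of $u_b$.

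Mollifying on parabolic cylinders of size proportional to $s$, we obtain a smooth function $s_*$ on $\mc D$ with
\[
s/2\le s_*\le s,\qquad |\nabla s_*|\le C,\qquad \partial_t^j\nabla^ks_*=O(s^{1-k-2j}).
\]
Constants implicit in $O(\cdot)$ may depend on the flow and on $a$. They will not enter the final estimate. Set
\[
p=n+10,\qquad V=p(p+1)s_*^{-2}.
\]
Then $V\le Cs^{-2}$ and $|\nabla V|\le Cs^{-3}$. Since $\Box s\le0$ and $|\nabla s|\le1$, we also have
\begin{equation}\label{eq:super}
(\Box+V)s^{-p}\ge0
\end{equation}
in the barrier sense.

Let $u$ be the minimal nonnegative solution on $\mc D$ of
\[
(-\partial_t-\Delta+R+V)u=0,\qquad u(b)=u_b .
\]
It is obtained by exhausting $\mc D$ by finite stacks of product cylinders and solving Dirichlet problems. The strong maximum principle gives $u>0$ for $t<b$.

By duality and \eqref{eq:super}, we have $\int u(t)\le1$ and $\int s^{-p}u(t)\le4^p$. H\"older's inequality then gives
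\begin{equation}\label{eq:moments}
\int\big(V+|\nabla V|^2\big)u\,dg(t)\le C .
\end{equation}
Interior estimates on cylinders of size proportional to $s$ give $|\nabla^ku|=O(s^{10-k})$ for $k\le2$. For a nonnegative function, $|\nabla u|^2/u$ is bounded by the local scale-invariant $C^2$ norm. Hence $v[u]=O(s^8)$. In particular no mass crosses the boundary of $\mc D$, and by \eqref{eq:moments} the mass $m=\int u(a)$ lies in $[1/2,1]$.

\smallskip
\noindent\emph{An integral Harnack inequality.}
Let $\tau=\tau_0+b-t$, so that $\tau\le2\theta$, and define $f$ and $w$ from $u$ and $\tau$. Put
\[
\mc L=\partial_\tau-\Delta+2\nabla f\cdot\nabla,\qquad \Delta_f=\Delta-\nabla f\cdot\nabla .
\]
The potential adds the term $V$ to $\partial_\tau f$. Perelman's identity \cite[Proposition 9.1]{Perelman} therefore becomes
\[
\mc Lw=-2\tau\Big|\Rc+\nabla^2f-\frac g{2\tau}\Big|^2+2\tau\Delta_fV+V .
\]

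Let $\Gamma(y)=\frac12\big(y+\sqrt{y^2+4\theta^2}\big)$. Then
\[
y_+\le\Gamma\le y_++\theta,\qquad 0\le\Gamma'\le1,\qquad 0\le\Gamma''\le\frac1{4\theta}.
\]
Define $J=\int\Gamma(w-\mu)\,u\,dg$. The operator $\Delta_f$ is symmetric with respect to $u\,dg$, so
\begin{align*}
\frac{dJ}{d\tau}
&=\int\big(\Gamma'\mc Lw-\Gamma''|\nabla w|^2-V\Gamma\big)u\\
&\le\int\Big(V-\Gamma''\big(|\nabla w|^2+2\tau\langle\nabla w,\nabla V\rangle\big)\Big)u\\
&\le\int\big(V+\tau^2\Gamma''|\nabla V|^2\big)u\ \le\ C .
\end{align*}
To justify this computation, insert a cutoff $\zeta=\zeta(s_*/\epsilon)$. The additional terms are
\[
\int\Gamma u\,(\partial_\tau+\Delta)\zeta\qquad\text{and}\qquad -2\tau\int\Gamma'u\,\langle\nabla V,\nabla\zeta\rangle .
\]
Both are $O(\epsilon^6)$, so they disappear as $\epsilon\to0$.

As $t\nearrow b$, the functions $v[u]$ are bounded and converge almost everywhere to $v[u_b]$. By \eqref{eq:final}, $J$ has a limit at most $2\theta$. Hence $J\le C\theta$ at time $a$, and
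\begin{equation}\label{eq:upper}
\int v[u(a)]\,dg(a)\le\mu m+C\theta .
\end{equation}

\smallskip
\noindent\emph{The initial slice.}
If $a$ is small enough, the time-$a$ slice of $\mc D$ lies in the chart of (H). On it we then have $R\ge-2$, and the Euclidean isoperimetric inequality holds up to a factor $1-C\delta$. We apply spherical symmetrization and the Euclidean logarithmic Sobolev inequality, as in \cite[Section 10]{Perelman}, to get
\[
\int v[u(a)]\,dg(a)\ge-C(\delta+\theta)-m\log m\ge-C(\delta+\theta).
\]
Since $m\ge1/2$, the lemma follows from \eqref{eq:upper}.
\end{proof}

\subsection{The curvature estimate}

\begin{proposition}\label{prop:pseudo}
There are $\delta,\theta>0$, depending only on $n$, such that \emph{(H)} implies
\[
|\Rm|\le\frac1{2t}\quad\text{on }\overline{B_t(x,\sqrt t)}\quad\text{for all }t\in(0,t_1].
\]
\end{proposition}

\begin{proof}
Suppose not. Take counterexamples with $r=1$ and $\delta,\theta\to0$, and choose $A\to\infty$ with $A\sqrt\theta\to0$.

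We pick points as in \cite[Section 10]{Perelman}. Start from a point that violates the conclusion. Given a point $(\bar y,\bar t)$ with $Q=|\Rm|(\bar y,\bar t)>1/(2\bar t)$, look for a point $(y,t)$ with $t\le\bar t$ and
\[
|\Rm|(y,t)>\max\{4Q,1/(2t)\},\qquad d_t(x,y)\le d_{\bar t}(x,\bar y)+AQ^{-1/2}.
\]
If there is one, pass to it. All these points lie in the compact set $\{d_t(x,\cdot)\le(1+3A)\sqrt\theta\}$, so the process stops.

At the final point we have $|\Rm|\le4Q$ wherever $\bar t/2\le t\le\bar t$ and $d_t(x,\cdot)\le d_{\bar t}(x,\bar y)+AQ^{-1/2}$. The distance distortion estimate \cite[Lemma 8.3(b)]{Perelman} then gives, for large $A$,
\[
|\Rm|\le4Q\quad\text{on }B_{\bar t}\big(\bar y,\tfrac A2Q^{-1/2}\big)\times\big[\bar t-\tfrac1{4Q},\bar t\,\big].
\]
Shi's estimates bound the derivatives of curvature at time $\bar t$ on a slightly smaller ball.

Lift $\bar y$ along a minimizing geodesic from $x$. The ball of radius $\frac A2Q^{-1/2}$ about the lift lies in $B_{\bar t}(\tilde x,1/2)$. Rescale it by $Q$, and note that $1/(2Q)<\bar t\le\theta$. By Lemma \ref{lem:entropy}, the rescaled balls have $\mu\ge-o(1)$ at all scales $\tau\le1/2$. They are therefore noncollapsed \cite[Section 4]{Perelman}. A subsequence converges to a complete nonflat manifold $(M_\infty,h)$, with bounded curvature and curvature derivatives, for which $\mu(M_\infty,h,\tau)\ge0$ when $\tau\le1/2$.

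Run Shi's flow from $h$ for a short time $\tau_1\le1/2$, and let $u$ be a conjugate heat kernel based at time $\tau_1$. By \cite[Section 9]{Perelman} and \cite{CTY}, the integral $\int v[u]$ is nonpositive and nondecreasing in time. It is nonnegative at time zero, so it vanishes identically. Hence $\Rc+\nabla^2f=g/2\tau$, and the flow shrinks self-similarly toward time $\tau_1$. Its curvature remains bounded, so it is flat. This is a contradiction.
\end{proof}

\section{Proof of Proposition \ref{prop:discs}}

Let $\delta$ and $\theta$ be as in Proposition \ref{prop:pseudo}, decreased if necessary, and let $\delta_1=\delta/10$. Choose $r_0\le1$ so small that, on tangent balls of radius $2r_0$, the pullback of $\bar g$ by its exponential map is within a factor $1+\delta_1$ of the Euclidean metric.

Let $x\notin\mc R_\tau$. There is a largest $t_1\in(0,\tau)$ with $x\in\mc R_{t_1}$. Define $U$ by \eqref{eq:U}. For small $\theta$ we have $\sigma_x\le3r$ on $U$.

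\subsection{The loop}

Consider the lift to $\tilde U$ of the $\bar g$-exponential map at $x$, on the tangent ball of radius $3r/2$. If it were injective, then (H) would hold. By Proposition \ref{prop:pseudo} and continuity, $x$ would then remain regular beyond $t_1$.

So the lift is not injective. There are no conjugate points at this scale, so Klingenberg's argument gives a $\bar g$-geodesic loop at $\tilde x$ of length at most $3r$. Its projection $\gamma_x\subset M\times\{0\}$ is contractible in $U$.

Let $\tilde S$ be a disc in $U$ spanning $\gamma_x$, and let $S_x$ be its image under the projection $M\times[0,t_1]\to M\times\{0\}$. The two discs are homotopic in $M\times[0,t_1]$ relative to their common boundary.

\subsection{Property (a)}

Let $z\in\mc R_\tau$ with $d(x,z)\ge10r$. Choose a smooth bounded function $\varphi$ with
\[
\varphi(x)=0,\qquad\varphi(z)=9r,\qquad|\nabla\varphi|_{g(0)}\le2 .
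\]
Apply \eqref{eq:osc} on $[0,t_1]$, once based at $z$ and once based at $x$. This gives
\[
9r-C\sqrt t\le\hat\varphi(z,t)\le2\sigma_x(z,t).
\]
For small $\theta$ it follows that $\sigma_x(z,t)>3r$ for all $t\le t_1$. Thus the worldline of $z$ misses $U$, and $z\notin S_x$.

\subsection{Property (b)}

Let $Z=G^{-1}(N)$ be $r$-visible from $x$. Regard $G$ as a map to $\RR^3$. It satisfies $|\nabla G|_{g(0)}\le1/(5r)$, so by Lemma \ref{lem:caloric} its extension $\hat G$ never vanishes. On $U$ we have $|\hat G+N|\le3/5$.

Let $\alpha$ be a $2$-form on $S^2$ of integral one, supported in the open hemisphere about $N$. The pullback of $\alpha$ by $\hat G/|\hat G|$ is closed on $M\times[0,t_1]$ and vanishes on $U$. By Stokes' theorem,
\[
\pm\lk(\gamma_x,Z)=\int_{S_x}G^*\alpha=\int_{\tilde S}\big(\hat G/|\hat G|\big)^*\alpha=0 .
\]
This proves Proposition \ref{prop:discs}. \qed

\section{Proof of Proposition \ref{prop:geom}}\label{sec:geom}

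From now on there is no flow. The manifold $M^3$ is noncompact and simply connected, $\bar g$ is a reference metric, and $\mc R$ has the disc property at a small scale $r$. Every point outside $\mc R$ has injectivity radius at most $3r/2$. We first exclude collapse to dimension two, and then collapse to dimension one.

\subsection{Circle bundles}

Let $D_a\subset\RR^2$ denote the open disc of radius $a$ about the origin.

\begin{lemma}\label{lem:circle}
For each $\delta\in(0,\rho/10]$ there is $\epsilon>0$ with the following property. Let $r\le\epsilon$, let $W\subset M$ be open, and let $\Pi:W\to D_{2\delta}$ be a circle bundle such that, on $W$,
\[
|d\Pi|\le2,\qquad d(y,y')\le2|\Pi(y)-\Pi(y')|+\epsilon,\qquad\inj\le\epsilon .
\]
Then $\Pi^{-1}(0)\subset\mc R$.
\end{lemma}

\begin{proof}
Suppose that some $x$ in $F=\Pi^{-1}(0)$ is not in $\mc R$. Put $\varrho=|\Pi|$ on $W$ and $\varrho=2\delta$ elsewhere, and let
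\[
O=(M\setminus\mc R)\cup\{\varrho<3\delta/2\}.
\]
This set is open.

Compose $\Pi$ with a degree-one map to $S^2$ which equals $-N$ outside a disc of radius $\delta/4$. For small $\epsilon$, this shows that the fibers at $\varrho=\delta$ are $r$-visible from $x$. It also shows that $F$ is $r$-visible from every point with $\varrho\ge3\delta/2$.

\smallskip
\noindent\emph{Step 1: A collapsed cyclic cover.}
Since $W\subset B(x,\rho)$, property (R2) shows that $\gamma_x$ is homotopic, close to $F$, to $kF$ for some integer $k\ne0$. We orient $F$ so that $k>0$. By (a), $kF$ bounds a chain in $O$. By (b), $\lk(F,F')=0$ for every other fiber $F'$.

Let $\hat M$ be the infinite cyclic cover of $M\setminus F$ defined by $\lk(\cdot,F)$. Make it complete by a conformal change supported in $\{\varrho<\delta/16\}$. We claim that
\begin{equation}\label{eq:thin}
\inj_{\hat M}\le2\epsilon\qquad\text{over }O\cap\{\varrho\ge\delta/8\}.
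\end{equation}
If $\delta/8\le\varrho(z)<3\delta/2$, there is a geodesic loop at $z$ of length at most $2\epsilon$. It is homotopic in $W\setminus F$ to a multiple of a fiber, so it lifts to a loop. If $\varrho(z)\ge3\delta/2$, then $z\notin\mc R$ and $F$ is visible from $z$. Property (b), now applied at $z$, gives $\lk(\gamma_z,F)=0$, so $\gamma_z$ lifts to a loop. This proves \eqref{eq:thin}.

\smallskip
\noindent\emph{Step 2: An invariant function.}
By Poincar\'e duality, the chain bounded by $kF$ determines a smooth map $M\setminus F\to\RR/\ZZ$. It has periods $k\lk(\cdot,F)$ and vanishes outside a compact set $K\subset O$. We may assume that $K\supset\{\varrho\le\delta\}$. The fibers do not link $F$, so we may also assume that the map equals $k\vartheta$ on $\{0<\varrho\le\delta\}$, where $\vartheta\in\RR/\ZZ$ is the angular coordinate of the disc.

Lift the map to $\psi:\hat M\to\RR$. The generating deck transformation adds $k$ to $\psi$. The part of $\hat M$ over $\{0<\varrho\le\delta\}$ is a circle bundle over a strip with coordinates $(\varrho,\vartheta)\in(0,\delta]\times\RR$, and there we can arrange that $\psi=k\vartheta$.

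Let $\hat K$ be the preimage of $K\cap\{\varrho\ge\delta/8\}$. By \eqref{eq:thin} and (C1), a closed $C\epsilon$-neighborhood of $\hat K$ lies in the domain of an $F$-structure of positive rank. The orbits meeting $\hat K$ have diameter at most $2c_1\epsilon$. Cover the domain by connected saturated open sets $W_j$, each of which is disjoint from $\hat K$ or has diameter at most $C\epsilon$. Choose points $p_j\in W_j$ and a subordinate invariant partition of unity $\chi_j$, and define
\[
\bar\psi=\sum_j\psi(p_j)\chi_j .
\]
This function is smooth and invariant. In the region $\{\varrho\ge\delta/4\}$ it has three further properties.
\begin{itemize}
\item It is integer-valued outside the $C\epsilon$-neighborhood of $\hat K$.
\item It differs from $\psi$ by a bounded amount, and $\psi$ is proper on that neighborhood.
\item It satisfies $|\bar\psi-k\vartheta|\le Ck\epsilon/\delta$ where $\varrho\le3\delta/4$.
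\end{itemize}
Let $c\in(0,1)$ be a regular value of $\bar\psi$, and put $\Sigma=\{\bar\psi=c\}$. Then $\Sigma$ is a saturated orientable surface, and $\Sigma\cap\{\varrho\ge\delta/4\}$ is compact. Where $\delta/4\le\varrho\le3\delta/4$, it lies over the thin sector $|\vartheta-c/k|\le C\epsilon/\delta$.

\smallskip
\noindent\emph{Step 3: Parity.}
Let $q=(\delta/2,c/k)$, a point of the strip. Let $\mc C\subset\hat M$ be the solid torus over the disc of radius $\delta/5$ about $q$.

Use the functions $\chi_j$ to approximate the distance from $q$ by an invariant function. Take the component of a generic sublevel set that contains the fiber over $q$, and fill in its compact complementary components in $\mc C$. We obtain a saturated compact domain $E\subset\mc C$ with these properties: it contains the fibers within $\delta/20$ of $q$, it lies over the disc of radius $\delta/10$, and its boundary is transverse to $\Sigma$. The boundary $\partial E$ is connected, because every closed surface in a solid torus separates.

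Let $\Sigma'$ be the part of $\Sigma\setminus\operatorname{int}E$ on which $\varrho>\delta/2$. Since $\Sigma\cap\{\varrho=\delta/2\}\subset\operatorname{int}E$, this is a compact saturated orientable surface with boundary in $\partial E$. Each of its components with boundary is foliated by circle orbits, so is an annulus. Hence $\partial\Sigma'$ has an \emph{even} number of components.

On the other hand, $\partial\Sigma'$ is homologous in $\mc C$ to the intersection of $\Sigma$ with a generic cylinder $\{\varrho=\text{const}\}$ near $\varrho=2\delta/3$. That intersection is a level set of $\bar\psi$, which tends to $\pm\infty$ at the two ends of the cylinder. So $\partial\Sigma'$ represents a generator of $H_1(\mc C)=\ZZ$.

In particular, $\Sigma$ meets $\partial E$. As the intersection is transverse, $\partial E$ is not a single orbit, and so it is a torus foliated by circle orbits. These circles are mutually isotopic, so the components of $\partial\Sigma'$ all have the same class in $H_1(\mc C)$ up to sign. Their sum is a generator, so their number is \emph{odd}. This contradiction proves the lemma.
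\end{proof}

\subsection{Reduction to dimension one}

Fix a small $\eta>0$. Call a point $z$ \emph{linear} if the pointed ball $B(z,\rho)$ is within Gromov--Hausdorff distance $\eta\rho$ of a pointed ball of radius $\rho$ in a line or a half-line. We fix one such model for each linear point.

\begin{lemma}\label{lem:linear}
If $r$ is small enough, depending on $\eta$, $\rho$ and the $\Lambda_k$, then every point within distance $10r$ of $M\setminus\mc R$ is linear.
\end{lemma}

\begin{proof}
Otherwise there are examples $(M_i,\mc R_i)$ with $r_i\to0$, and points $x_i\notin\mc R_i$ that lie within $10r_i$ of points which are not linear. Since $\inj(x_i)\to0$, a subsequence of $(M_i,x_i)$ collapses to a noncompact space $(X,x_\infty)$ of dimension one or two. It cannot be a line or a half-line, so $\dim X=2$.

By (C2), we can choose $a\in(0,\rho)$ so that no singular point of $X$ lies at distance $a$ from $x_\infty$. By (R2), the connected set $S_{x_i}$ is not contained in $B(x_i,\rho)$. It therefore contains a point $z_i$ at distance $a$ from $x_i$, and $z_i\notin\mc R_i$ for large $i$ by (a).

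A subsequence of the $z_i$ converges to a smooth point of $X$. By (C2), Lemma \ref{lem:circle} applies at $z_i$ with a fixed $\delta$ for all large $i$. It gives $z_i\in\mc R_i$, a contradiction.
\end{proof}

\subsection{Tubes and caps}

Put $\ell=\rho/100$. We call a quantity \emph{negligible} if its ratio to $\ell$ tends to zero with $\eta$. Take $\eta$ small, and take $r$ negligible and as in Lemma \ref{lem:linear}.

Let $x\notin\mc R$. By (a), every point of the compact connected set $S_x$ is linear. Since $M$ is noncompact, we can choose a point $o$ at distance greater than $2\rho$ from $S_x$. Let $h=d(o,\cdot)$, and write $h(S_x)=[a,b]$.

\smallskip
\noindent\emph{The function $h$ is a coordinate along the model.}
Let $z\in S_x$. We claim that the minimizing geodesics to $o$ from points of $B(z,\rho/2)$ all run in the same direction of the model. Otherwise, two points at negligible distance from each other would have geodesics running in opposite directions. Since $h$ decreases along these geodesics, neither returns to the starting section. They would close up to a loop crossing the tube exactly once, contrary to $H^1(M;\ZZ)=0$.

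It follows that, on $B(z,\rho/2)$, the function $h$ agrees up to a negligible error with an affine function of slope $\pm1$ on the model. In particular, its level sets in this ball have negligible diameter.

\smallskip
\noindent\emph{The disc lies in a single tube.}
Choose $z_0\in S_x$ with $h(z_0)=a$. The section $\{h=a-\ell\}\cap B(z_0,\rho/2)$ separates $z_0$ from $o$, again because $H^1(M;\ZZ)=0$. Let $Q$ consist of this section and the points it separates from $o$. Then $S_x\subset Q$, and every minimizing geodesic from $Q$ to $o$ stays in $Q$ until it reaches the section.

We claim that $Q\cap\{h=c\}$ has negligible diameter for all $c\in[a-\ell,b+3\ell]$. This is true for $c=a-\ell$. Suppose it is true for some $c\le b$. Then that level lies within $2\ell$ of a point $z\in S_x$. Every point of $Q$ with $c\le h\le c+5\ell$ descends to that level along a geodesic, and so lies in $B(z,8\ell)$. The previous paragraph then proves the claim for these levels, and we continue by induction.

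Now suppose $y\in Q$, $h(y)\le b+\ell$, and $Q$ contains a point $y'$ with $h(y')=h(y)+\ell/4$. Then $d(y,y')-\ell/4$ is negligible. By Toponogov's theorem, every minimizing geodesic from $y$ to $o$ makes an obtuse angle with a minimizing geodesic from $y$ to $y'$. So $y$ is not a critical point of $h$. The isotopy lemma for distance functions \cite{Cheeger} therefore gives:
\begin{enumerate}
\item[($*$)] If $a-\ell\le c\le b+\ell$ and $Q$ reaches the level $c+\ell/4$, then $Q\cap\{h\le c\}$ is homeomorphic to a product of a level set with $[a-\ell,c]$, with $h$ as the second coordinate.
\end{enumerate}

Call a linear point \emph{terminal} if its model is a half-line and it corresponds to a point within $\ell$ of the endpoint.

\smallskip
\noindent\emph{Terminal points lie in $\mc R$.}
Suppose that $x$ is terminal. Then $Q$ does not reach the level $h(x)+2\ell$, so
\[
Q\cap\{h\ge h(x)-\ell\}\subset B(x,\rho).
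\]
By ($*$), $Q$ retracts onto this set, and the retraction fixes $\gamma_x$. Since $\gamma_x$ is contractible in $S_x\subset Q$, it is contractible in $B(x,\rho)$. This contradicts (R2).

\smallskip
\noindent\emph{All other points lie in $\mc R$.}
We now know that no point outside $\mc R$ is terminal. A point of $S_x$ at which $h=b$ is within $10r$ of a point outside $\mc R$. Hence $Q$ reaches the level $b+\ell/2$.

By ($*$), the set $Q\cap\{h\le b+\ell/8\}$, which contains $S_x$, retracts onto
\[
Q\cap\{|h-h(x)|\le\ell/8\}\subset B(x,\rho).
\]
Again $\gamma_x$ is contractible in $B(x,\rho)$, contrary to (R2). Thus $\mc R=M$. This proves Proposition \ref{prop:geom}, and with it Theorem \ref{thm:main}. \qed

\section{Uniqueness and analyticity.}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
For compact $M$ this is Hamilton's theorem \cite{Hamilton}, so assume $M$ is noncompact. After rescaling, we may suppose that $|\Rm(g_0)|\le1$ and $R(g_0)\ge-1$. Theorem \ref{thm:main}, with $\hat g=g_0$, gives $|\Rm|\le1/t$ for $0<t\le\min\{T,T_0\}$.

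We now use Chen's local estimate \cite[Theorem 3.1]{Chen}. It states that if $|\Rm|\le1$ on $B_0(x,1)$, and $|\Rm|\le1/t$ on the relatively compact balls $B_t(x,1)$, then $|\Rm|(x,t)\le C$. Thus $g(t)$ has uniformly bounded curvature for a short time. By the theorem of Chen and Zhu \cite{ChenZhu}, it agrees with $g_S(t)$ during that time.

Consider the set of $t\in[0,T]\cap[0,T_*)$ such that $g=g_S$ on $[0,t]$. It is closed. At any time in this set the metric is complete with bounded curvature, so the argument above can be restarted there. Hence the set is also open, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:analytic}]
By Theorem \ref{thm:unique}, each solution in question has uniformly bounded curvature on $M\times[0,\Omega]$. The conclusions are then Theorem 1 and Corollary 2 of \cite{KotschwarTA}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unbounded}]
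Both solutions satisfy \eqref{eq:main}. By \cite[Theorem 1.1]{Lee}, two complete solutions on a noncompact manifold coincide if they have the same smooth initial metric and curvature bounded by a multiple of $1/t$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CTY} A. Chau, L.-F. Tam, and C. Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. 63 (2011).

\bibitem{Cheeger} J. Cheeger, \emph{Critical points of distance functions and applications to geometry}, Lecture Notes in Math. 1504, Springer, 1991.

\bibitem{CFG} J. Cheeger, K. Fukaya, and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992).

\bibitem{CG1} J. Cheeger and M. Gromov, \emph{Collapsing Riemannian manifolds while keeping their curvature bounded. I}, J. Differential Geom. 23 (1986).

\bibitem{CG2} J. Cheeger and M. Gromov, \emph{Collapsing Riemannian manifolds while keeping their curvature bounded. II}, J. Differential Geom. 32 (1990).

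\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem{ChenZhu} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem{Fukaya1} K. Fukaya, \emph{Collapsing Riemannian manifolds to ones of lower dimensions}, J. Differential Geom. 25 (1987).

\bibitem{Fukaya2} K. Fukaya, \emph{Hausdorff convergence of Riemannian manifolds and its applications}, Adv. Stud. Pure Math. 18-I (1990).

\bibitem{GiesenTopping} G. Giesen and P. M. Topping, \emph{Ricci flows with bursts of unbounded curvature}, Comm. Partial Differential Equations 41 (2016).

\bibitem{Hamilton} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).

\bibitem{HP1} S. Huang and Z. Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

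\bibitem{HP2} S. Huang and Z. Peng, \emph{Local entropy and pseudolocality for complete Ricci flows}, arXiv:2612.05623.

\bibitem{KotschwarBU} B. Kotschwar, \emph{Backwards uniqueness of the Ricci flow}, arXiv:0906.4920.

\bibitem{KotschwarTA} B. Kotschwar, \emph{Time-analyticity of solutions to the Ricci flow}, arXiv:1210.3083.

\bibitem{Lee} M.-C. Lee, \emph{Uniqueness of Ricci flow with scaling invariant estimates}, arXiv:2503.20292.

\bibitem{Perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Rothaus} O. S. Rothaus, \emph{Logarithmic Sobolev inequalities and the spectrum of Schr\"odinger operators}, J. Funct. Anal. 42 (1981).

\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem{ToppingS} P. M. Topping, \emph{Ricci flows with unbounded curvature}, arXiv:1408.6866.

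\bibitem{ToppingU} P. M. Topping, \emph{Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. 19 (2015).

\bibitem{Wang} B. Wang, \emph{The local entropy along Ricci flow. Part A: the no-local-collapsing theorems}, Camb. J. Math. 6 (2018).

\end{thebibliography}

\end{document}
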